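\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\D{\mathbb D}
\def\E{\mathbb E}\def\PP{\mathbb P}\def\bE{\mathbf E}\def\bP{\mathbf P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\<{\langle}\def\>{\rangle}
\begin{document}
\title[Almost prime number theorems]{Almost prime number theorems for functions of polynomial complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the analogue of Sarnak's conjecture for integers with a fixed number of prime factors. For each $k\ge2$, every totally ergodic arithmetic function of polynomial complexity has the same mean value on products of $k$ primes as on all integers. The averages are the ordinary ones, and no scale is excluded. In particular, Ratner's equidistribution theorem holds along products of $k$ primes for every unipotent orbit with connected closure. This extends a theorem of Forni, Kanigowski and Radziwi\l\l.
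\textsc{MSC classes}. 37A44, 11N37, 37A17
\end{abstract}
\maketitle

\section{Introduction}
Let $l^\infty(\N)$ be the algebra of bounded arithmetic functions, with the shift $Af(n)=f(n+1)$. The M\"obius function $\mu$ is \emph{disjoint} from $f$ if $\sum_{n\le N}\mu(n)f(n)=o(N)$. For periodic $f$ this is a form of the prime number theorem in progressions. Sarnak \cite{Sa} proposed a wide extension.

\begin{conjecture}
If $(X,T)$ has zero topological entropy, then $\mu$ is disjoint from $g(T^nx)$ for all $x\in X$ and $g\in C(X)$.
\end{conjecture}

Wei \cite{We} showed that disjointness from rigid systems is equivalent to disjointness from asymptotically periodic functions, and that both follow from the two-point Chowla conjecture. That conjecture has since been proved \cite{OA1}. But a main reason for studying $\mu$ is the distribution of primes, and there much less is known. Let $\PP_k(N)$ be the set of $n\le N$ that are products of exactly $k$ primes, and write $\E$ for the average over a finite set.

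\begin{problem}\label{prob}
Suppose that the orbit of $x$ is equidistributed for a measure $\lambda$. When is it true that, for all continuous $g$ of compact support,
\begin{equation}\label{pk}
\lim_{N\to\infty}\E_{n\in\PP_k(N)}\,g(T^nx)=\int g\,d\lambda\,?
\end{equation}
\end{problem}

This has been studied one class of systems at a time. For $k=1$ there are theorems for nilsystems \cite{GT2}, automatic sequences \cite{Mu} and analytic skew products \cite{KLR}, among others. For $k\ge2$ there are theorems for some Toeplitz systems \cite{FKL} and some horocycle flows \cite{FKR}; see also \cite{SU,Mc}. We give an answer for all $k\ge2$ that assumes no algebraic or arithmetic structure.

\subsection{Functions of polynomial complexity}
A \emph{block} of $f$ of length $\ell$ is a vector $(f(n+1),\dots,f(n+\ell))$ with $n\ge0$.

\begin{definition}
Let $N_f(\ell)$ be the least number of closed balls of radius $1/\ell$, in the supremum norm, that cover the blocks of length $\ell$. We say that $f$ has \textbf{polynomial complexity} if $N_f(\ell)\le\ell^C$ for some $C$ and all $\ell\ge2$.
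\end{definition}

\begin{definition}
Extend $f$ to $\Z$ by zero. We call $f$ \textbf{totally ergodic} if $\E_{n\le N}\delta_{A^nf}$ converges weak* to a measure $\kappa$ that is ergodic for every $A^q$, $q\ge1$.
\end{definition}

For a function with finite range, the first condition says that the number of distinct blocks grows at most polynomially.

\subsection{The almost prime number theorem}
\begin{theorem}\label{main}
Let $f\in l^\infty(\N)$ be totally ergodic and of polynomial complexity. Then for every $k\ge2$,
\[\lim_{N\to\infty}\E_{n\in\PP_k(N)}f(n)=\lim_{N\to\infty}\E_{n\le N}f(n).\]
\end{theorem}

The function $(-1)^n$ shows that ergodicity alone is not enough. Nor can polynomial complexity be replaced by zero entropy or asymptotic periodicity: the indicator function of the products of $k$ primes has both properties, and $\kappa$ is then a point mass.

Theorem \ref{main} comes from the following bilinear estimate. The letters $p,p',\varpi$ always denote primes.

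\begin{theorem}\label{bil}
Let $f$ be as in Theorem \ref{main}, with mean zero. Fix $j\ge1$, $\epsilon>0$ and an interval $I\subset[1,2]$. As $M\to\infty$,
\[\E_{m\in\PP_j(M)}\big|\E_{p\in PI}f(pm)\big|^2\to0\]
uniformly for
\begin{equation}\label{range}
\exp((\log M)^{\epsilon})\le P\le\exp((\log M)^{1-\epsilon}).
\end{equation}
\end{theorem}

We obtain no rate of convergence, and the method does not reach $k=1$. One input is recent: Appendix \ref{appB} uses the theorem of \cite{OA2} that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$.

\subsection{Applications to dynamical systems}
The closest earlier result rests on the effective equidistribution theorem of \cite{LMW}.

\begin{theorem}[{\cite[Theorems 1.1, 1.2]{FKR}}]
Let $\Gamma<SL_2(\R)$ be a cocompact arithmetic lattice or $SL_2(\Z)$. Then \eqref{pk} holds with $k=2$ for every infinite orbit of the time-one horocycle map.
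\end{theorem}

Theorem \ref{main} removes the restrictions on the group and the lattice. It needs only the qualitative theorem of Ratner.

\begin{corollary}\label{ratner}
Let $\Gamma$ be a lattice in a connected Lie group $G$, let $u\in G$ be $\operatorname{Ad}$-unipotent, and let $x\in G/\Gamma$. Suppose that the closure of $\{u^nx\}$ is connected, and let $\lambda$ be its homogeneous probability measure. Then \eqref{pk} holds for $T=u$ and all $k\ge2$.
\end{corollary}

\begin{corollary}\label{systems}
Let $T$ be a continuous map of a compact metric space $X$. Suppose that for every $n\ge2$ the space is covered by $n^C$ sets of diameter at most $1/n$ in the metric $\max_{0\le i\le n}d(T^ix,T^iy)$. Then \eqref{pk} holds for all $k\ge2$ whenever $x$ is generic for a totally ergodic measure $\lambda$. In particular, it holds at every point of every uniquely ergodic map
\[(x_1,\dots,x_d)\mapsto(x_1+\alpha,\ x_2+\phi_1(x_1),\ \dots,\ x_d+\phi_{d-1}(x_1,\dots,x_{d-1}))\]
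of $(\R/\Z)^d$ with H\"older continuous $\phi_i$.
\end{corollary}

The covering condition holds for subshifts of polynomial word complexity. It also holds for diffeomorphisms of compact manifolds with polynomial derivative growth, such as smooth time changes of horocycle flows. For rigid systems, no rate of rigidity is required.

The proof lifts a correlation between $f(pm)$ and $f(p'm)$ to the scale $pp'm$. There it becomes a correlation between $f$ and functions that are nilsequences on blocks of length $P$. The main difficulty is that the nilsequences on different blocks may be unrelated. Frequencies that recur from block to block are excluded by total ergodicity. The remaining ones yield a joining that is incompatible with polynomial complexity.

Several ideas are borrowed. The independence of blocks and residues is the theme of \cite{Ta}, and lifting to common multiples appears in \cite{MRT,Wa}. Section \ref{sec3} uses sampling in the manner of \cite{AKK}. Section \ref{sec4} adapts the strategy of \cite{FH}, an argument of Jenvey \cite{Je}, and the lifting of disjointness in \cite{Fu}. Section \ref{sec5} uses higher order characters on ultraproducts as in \cite{GTZ,Sz}, and glues pairwise independent joinings as in \cite{dJR,Ki}.

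Section \ref{sec2} collects notation and tools. Sections \ref{sec3}--\ref{sec5} contain the main argument. Theorems \ref{main} and \ref{bil} are proved in Section \ref{sec6}, and the corollaries in Section \ref{sec7}. The sieve estimates and a short interval estimate are in the appendices.

\section{Preliminaries}\label{sec2}
From now on $f$ is as in Theorem \ref{main}. We may assume that it has mean zero, takes values in the closed unit disc $\D$, and satisfies $N_f(\ell)\le\ell^C$ with $C$ a positive integer. Implied constants may depend on $C$. We write $[H]=\{1,\dots,H\}$, $e(x)=e^{2\pi ix}$, and $\cC$ for complex conjugation.

The symbol $o(1)$ refers to $P,M\to\infty$ subject to \eqref{range}. The number $Y$ satisfies $Y\asymp P^2M$, so it exceeds every fixed power of $P$. Put
\[W=\prod_{\varpi\le\frac14\log P}\varpi\le P^{1/2},\qquad \nu(n)=\frac W{\varphi(W)}1_{(n,W)=1},\qquad\nu_x(n)=\nu(x+n).\]

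\begin{lemma}\label{holder}
Let $(g_h)_{h\in[H]}$ and $(w_h)_{h\in[H]}$ be random vectors. Suppose that $w$ always lies within $\delta$ of a finite set $\mathcal V\subset\D^H$. For even $r$,
\[\bE|\E_hg_hw_h|\le\delta\,\bE\E_h|g_h|+\Big(\sum_{v\in\mathcal V}\bE|\E_hg_hv_h|^r\Big)^{1/r}.\]
Each term of the last sum is at most $\E_{\mathbf h\in[H]^r}\big|\bE\prod_i\cC^ig_{h_i}\big|$.
\end{lemma}
\begin{proof}
Replace $w$ by the nearest $v$, bound the maximum over $v$ by the $l^r$ norm, and use Jensen's inequality. For the last assertion, expand the power.
\end{proof}

An entry of $\mathbf h\in[H]^r$ is \emph{$H_0$-isolated} if it differs from every other entry by at least $H_0$. When $H_0=1$ we just say \emph{isolated}. The proportion of tuples with no such entry is $O_{r,H_0}(H^{-r/2})$.

\begin{lemma}\label{residue}
Fix $D$ and an interval $I\subset[1,2]$. Let $Z:[Y]\to\cZ$ with $|\cZ|\le P^D$, and let $\Phi_p:\cZ\times\Z/p\Z\to\D$ for $p\in PI$. Then, uniformly in $Z$ and $\Phi_p$,
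\[\E_{x\le Y}\E_p\Phi_p(Z(x),x)=\E_{x\le Y}\E_p\E_{c\bmod p}\Phi_p(Z(x),c)+o(1).\]
\end{lemma}
\begin{proof}
We may assume that $\E_c\Phi_p(z,c)=0$. For even $r$, the Chinese remainder theorem gives
\[\sum_z\E_x|\E_p\Phi_p(z,x)|^r\ll_{r,I}P^D\big((P/\log P)^{-r/2}+P^r/Y\big).\]
This is $o(1)$ when $r>2D$.
\end{proof}

A \emph{nilsequence of degree $s$} on $\Z$ or $\Z^2$ is a function $\Psi(g(\cdot)\Gamma)$. Here $G/\Gamma$ is a filtered nilmanifold of degree at most $s$, the map $g$ is polynomial, and $\Psi$ is Lipschitz. A family has \emph{bounded complexity} if it uses finitely many nilmanifolds and bounded Lipschitz norms; the maps $g$ are unrestricted. We use the following facts about Gowers norms on intervals.

\begin{itemize}
\item[(U1)] A $\D$-valued function with $U^{s+1}$ norm at least $\delta$ has correlation $\gg_{s,\delta}1$ with a nilsequence of degree $s$ and complexity $O_{s,\delta}(1)$ \cite{GTZ}.
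\item[(U2)] If $\E|g|=O(1)$ and $\|g\|_{U^{s+1}}\to0$, then $\E g\psi\to0$ uniformly over nilsequences $\psi$ of degree $s$ and bounded complexity (\cite[Section 11]{GT1} and \cite[Appendix C]{GTZ}).
\item[(U3)] For all $s$ and $\delta>0$ there is a periodic function $\Lambda_V=\frac V{\varphi(V)}1_{(\cdot,V)=1}$ with $\|\Lambda-\Lambda_V\|_{U^s(PJ)}\le\delta+o(1)$ for every fixed interval $J\subset[1,2]$.
\end{itemize}
Fact (U3) is due to Green, Tao and Ziegler; see \cite[Theorem 1.3]{TT}. The number $V$ does not depend on $J$, because one may first compare $\Lambda$ with a finer model $\Lambda_{V'}$, and $\Lambda_V-\Lambda_{V'}$ is periodic.

\section{Interleavings}\label{sec3}
Let $I,I'\subset[1,2]$ be disjoint intervals, and let $\cP,\cP'$ be the sets of primes in $PI,PI'$. Put $\ell=\lfloor P^4\rfloor$ and $\<u,v\>=\E_{n\in[\ell]}u(n)\overline{v(n)}$. Define
\begin{gather*}
u_{p,c,b}(n)=p1_{p\mid c+n}f(b+\lceil n/p\rceil),\\
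u_{p,x}(n)=u_{p,x,\lfloor x/p\rfloor}(n)=p1_{p\mid x+n}f((x+n)/p),\\
U_x=\E_{p\in\cP}u_{p,x},\qquad U'_x=\E_{p'\in\cP'}u_{p',x}.
\end{gather*}
A \emph{$p$-interleaving} is a function $w(n)=\theta_cf(b_c+\lceil n/p\rceil)$, where $c=n\bmod p$, $|\theta_c|=1$ and $b_c\ge0$. The vectors $(w(n+hp))_{h\in[H]}$, $n\ge1$, lie within $2/H$ of a set of at most $H^{C+3}$ vectors that depends only on $f$ and $H$.

The function $u_{p,x}$ lives on a single class modulo $p$. We now replace $U_x$ by a bounded function that uses all classes and depends on only $O(\log P)$ bits of information about $x$.

\begin{proposition}\label{glue}
Let $\delta>0$. There is a map $Z:[Y]\to\cZ$ with $|\cZ|\le P^{O_\delta(1)}$, and for each $z\in\cZ$ there are an average $F_z=\E_{p\in\cP}w_{p,z}$ of $p$-interleavings and a function $\rho_z$ of period and size $O_\delta(1)$, such that
\[|\E_{x\le Y}\<\nu_xU'_x,U_x\>|\le|\E_{x\le Y}\<\rho_{Z(x)}U'_x,F_{Z(x)}\>|+\delta+o(1).\]
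\end{proposition}
\begin{proof}
Choose a set $\cB$ of at most $\ell^C$ positions such that every block of length $\ell$ is within $2/\ell$ of the block at some $b\in\cB$. At a cost of $o(1)$ we replace each $u_{p,x}$ by $u_{p,x,b(p,x)}$ with $b(p,x)\in\cB$. Since $Wpp'=o(\ell)$, the function $\nu_x\,p1_{p\mid c+n}\,p'1_{p'\mid c'+n}$ has mean $1+o(1)$ on $[\ell]$.

\emph{Step 1: sampling.} Choose $p_1,\dots,p_K\in\cP'$ independently and uniformly. For $p\in\cP$ put
\[\Delta=\max_{b\in\cB}|\<\nu_x(\E_iu_{p_i,x}-U'_x),u_{p,x,b}\>|.\]
We claim that the average of $\Delta$ over $x,p,p_1,\dots,p_K$ is $O(K^{-1/4})+o(1)$.

Let $\mu_i$ be the measure on $[\ell]$ with density $\nu_x\,pp_i1_{pp_i\mid x+n}$. Put $v_b(n)=f(b+\lceil n/p\rceil)$. Then $\<\nu_xu_{p_i,x},u_{p,x,b}\>=\int g_i\bar v_b\,d\mu_i$ with $|g_i|\le1$. By symmetrization it suffices to bound the average of
\[\Delta'=\E_{\sigma\in\{\pm1\}^K}\max_b\Big|\E_i\sigma_i\int g_i\bar v_b\,d\mu_i\Big|=\E_i\int g_i\,\E_\sigma\big(\sigma_i\theta_\sigma\bar v_{b_\sigma}\big)\,d\mu_i,\]
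where $b_\sigma$ and $|\theta_\sigma|=1$ attain the maximum. The Cauchy--Schwarz inequality gives
\begin{equation}\label{gram}
\Delta'^2\le2\,\E_\sigma\max_{b,b'}|\E_i\sigma_i\Gamma_i(b,b')|,\qquad\Gamma_i(b,b')=\int\bar v_bv_{b'}\,d\mu_i.
\end{equation}
Put $V(n)=\nu_x\,p1_{p\mid x+n}\bar v_bv_{b'}$ and $\Gamma(b,b')=\E_nV(n)$. Then
\[\Gamma_i-\Gamma=\sum_{a=1}^{p_i-1}e(ax/p_i)\,\E_nV(n)e(an/p_i).\]
The function $V$ depends only on $p,b,b'$ and $x\bmod pW$. It is $O(p\log P)$ and is supported on a progression with $\ell/p\gg P^3$ terms. The large sieve along this progression gives
\[\sum_{p'\in\cP'}\sum_{a=1}^{p'-1}|\E_nV(n)e(an/p')|^2\ll(\log P)^2.\]

Up to $o(1)$ in total variation, the variables $x\bmod pW$ and $(p_i,x\bmod p_i)$, $i\le K$, are independent, with uniform residues. Work under this product law and condition on $x\bmod pW$. For fixed $b,b'$, the events $|\Gamma_i-\Gamma|>P^{-1/4}$ are independent and have probability at most $P^{-1/3}$. There are at most $P^{8C}$ pairs $(b,b')$. So with probability $1-o(1)$, no pair has more than $24C+3$ exceptional indices $i$. In that case the right side of \eqref{gram} is $O(K^{-1/2})+o(1)$, which proves the claim.

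\emph{Step 2: filling in the other classes.} Fix $K$ and $p_1,\dots,p_K$ with $\E_{x,p}\Delta\le\delta/4+o(1)$. Let
\[Z(x)=\big(x\bmod W,\ (x\bmod p_i,\ b(p_i,x))_{i\le K}\big).\]
The function $G_z=\nu_x\E_iu_{p_i,x}$ depends only on $z=Z(x)$. For every $z$, $p\in\cP$ and $c\bmod p$, choose $|\theta|=1$ and $b\in\cB$ to maximize $\operatorname{Re}\<G_z,\theta u_{p,c,b}\>$. These choices define a $p$-interleaving $w_{p,z}$ with $\theta u_{p,c,b}=p1_{p\mid c+n}w_{p,z}$. When $c\equiv x$, the true function $u_{p,x}$ is a competitor. Hence
\[|\<\nu_xU'_x,u_{p,x}\>|\le\operatorname{Re}\<\nu_xU'_x,\,p1_{p\mid x+n}w_{p,Z(x)}\>+2\Delta.\]
Average over $x$ and $p$, and expand $U'_x$. For each $p'$, apply Lemma \ref{residue} to the enlarged data $(Z(x),x\bmod p',b(p',x))$. This replaces $p1_{p\mid x+n}$ by $1$, so
\[|\E_x\<\nu_xU'_x,U_x\>|\le|\E_x\<\nu_xU'_x,F_{Z(x)}\>|+\delta/2+o(1).\]

\emph{Step 3: removing $\nu$.} Let $\rho_z=\nu_x^Q$ be the truncation in Lemma \ref{small}. Replacing $\nu_x$ by $\rho_z$ costs at most
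\[\E_x\E_{p'}\max_{b\in\cB}|\<(\nu_x-\nu_x^Q)u_{p',x,b},F_{Z(x)}\>|.\]
By Lemma \ref{residue}, we may replace the class $x\bmod p'$ by a uniformly random class. The maximizers then form $p'$-interleavings. So this expression is $\E_x\<(\nu_x-\nu^Q_x)F'_x,F_{Z(x)}\>+o(1)$, where $F'_x$ is an average of $p'$-interleavings. By Lemma \ref{small} it is at most $\delta/2+o(1)$ for a suitable $Q=O_\delta(1)$.
\end{proof}

\section{The limit system}\label{sec4}
Fix $\delta$ and the objects given by Proposition \ref{glue}. Choose $x\le Y$ and $p\in\cP'$ uniformly, and then choose $n\in[\ell]$ uniformly subject to $p\mid x+n$. Let $(\Omega,\bP)$ be an ultraproduct of these spaces, with its Loeb measure. An \emph{internal} object is an ultralimit of objects on the finite spaces.

The map $S:n\mapsto n+p$, taken cyclically, is invertible and preserves $\bP$. The limit of $A^{(x+n)/p}f$ defines a factor map $\pi:\Omega\to(\D^\Z,\kappa,A)$. Let $\cX$ be the $\sigma$-algebra it generates.

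By Lemma \ref{residue}, the triple $(z,p,n)$, with $z=Z(x)$, is distributed as if its entries were independent and $n$ were uniform in $[\ell]$. Define the \emph{block index} $t=(z,\lfloor n/P\rfloor)$, and write $t+i$ for a shift of its second entry. Let $\eta\in[0,1)$ and $\tau\in I'$ be the limits of $\{n/P\}$ and $p/P$. Then $t,\eta,\tau$ are independent, $\eta$ and $\tau$ are uniform, and the law of $t$ is shift invariant. The map $S^h$ sends $t$ to $t+\lfloor\eta+h\tau\rfloor$.

Let $\cA_0$ be generated by the internal sets of block indices, by $\eta$ and $\tau$, and by the residues of $n$ and $p$ to fixed moduli. A \emph{piecewise nilsequence} is a function $\psi_t(n,p)$, where $(\psi_t)$ is an internal family of nilsequences on $\Z^2$ of bounded complexity. Let $\cA_s$ be generated by $\cA_0$ and the piecewise nilsequences of degree $s$. All these $\sigma$-algebras are $S$-invariant. For $s\ge1$, piecewise nilsequences are dense in $L^2(\cA_s)$.

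\begin{lemma}\label{base}
$\cX$ is independent of $\cA_0$.
\end{lemma}
\begin{proof}
Let $G$ be continuous with $\int G\,d\kappa=0$. By total ergodicity, each function $g(m)=G(A^mf)1_{m\equiv c\,(q)}$ has mean zero. Integrate $G\circ\pi$ over a set on which $t$ lies in an internal set, $\eta$ and $\tau$ lie in intervals, and $n,p$ lie in given classes modulo $q$. For fixed $x$ and a fixed block, $y=x+n$ runs through an interval of length $\asymp P$, and $m=y/p$ lies in one class modulo $q$. Sum the absolute values of these contributions over the $q$ possible classes. Their average over $x$ is $o(1)$ by Lemma \ref{short}.
\end{proof}

\begin{lemma}\label{struct}
The function $F=F_z(n)$ is $\cA_s$-measurable for $s=4C+12$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be generated by the piecewise nilsequences of degree $s$ that do not depend on $p$. Represent $F-\bE(F|\mathcal N)$ by a bounded internal function $G_z(n)$. Suppose it is not zero, so that $\bE G\bar F>0$.

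Apply Lemma \ref{holder} with $r=s$, a large fixed $H$, $g_h=G_z(n+hp)$ and $w_h=\overline{w_{p,z}(n+hp)}$, where now $p\in\cP$. Tuples with no isolated entry contribute $O(H^{-1/4})$. So for some $\mathbf h$ with an isolated entry,
\[\E_{z,n}\E_{p\in\cP}\prod_i\cC^iG_z(n+h_ip)\]
has a nonzero limit.

Restrict $n$ to one block at a time, and use the generalized von Neumann inequality for the forms $d$ and $n+h_id$. With (U3), it lets us replace the primes by a bounded weight $\Lambda_V(d)$. A second application shows that $G$ has $U^{s+1}$ norm bounded below on a positive proportion of the blocks. By (U1), $G$ correlates with an $\mathcal N$-measurable function. This is a contradiction.
\end{proof}

\begin{lemma}\label{spec}
The system $(\Omega,\cA_s,S)$ has no eigenvalue $e(\alpha)$ with $\alpha$ irrational.
\end{lemma}
\begin{proof}
We may take $s\ge1$. Let $u(z,n,d)=\psi_t(n,d)$ be a piecewise nilsequence, where $d$ may now be any integer. Put
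\[E_H(z,n,d)=\E_{h\le H}e(-h\alpha)u(z,n+hd,d).\]
By the mean ergodic theorem it suffices to show that $E_H\to0$ in $L^2(\Omega)$. Below, the ultralimit is taken before $H\to\infty$.

Fix $z$ and $n$. On each of $O_H(1)$ intervals of $d$, both $|E_H|^2$ and $E_H\bar u$ are averages of nilsequences whose complexity is \emph{independent of $H$}. So for every $\gamma>0$, (U2) and (U3) give
\[\|E_H\|_{L^2(\Omega)}^2\le\gamma+O_\gamma(1)\,\E_{z,n}\E_{d\le2P}|E_H|^2.\]
By the mean ergodic theorem, the last average has the same limit as $\E_{z,n,d}E_H\bar u$. We show that this limit is zero.

Let $\omega_J(d)=\E_{J<\varpi\le2J}\varpi1_{\varpi\mid d}$, and expand the Gowers norm of $\omega_J-1$. A prime that occurs at $v$ vertices gives a factor $0$ if $v=1$, and $O(J^{v-2})$ otherwise. Such a coincidence has probability $O((J/\log J)^{1-v})$. Hence the norm tends to zero as $J\to\infty$.

By (U2) we may therefore insert the weight $\omega_J(d)$, with an error that is small uniformly in $H$. The average becomes
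\begin{equation}\label{jen}
\E_{z,n}\E_{d_0\le2P/J}\E_{J<j\le2J}\ c_{d_0}(j)\,E_H(z,n,jd_0)\overline{u(z,n,jd_0)},
\end{equation}
where $0\le c_{d_0}\ll\log J$ and $\E_jc_{d_0}(j)\le2$.

Let $(j_v)_{v\in\{0,1\}^{s+1}}$ be a cube in $(J,2J]$, and put $b=\prod_vj_v\cdot\sum_v(-1)^{|v|}/j_v\in\Z$. Translating $n$ by $d_0\prod_vj_v$ multiplies $\prod_v\cC^{|v|}E_H(z,n,j_vd_0)$ by $e(b\alpha)$, up to $O_J(1/H)$. If $b\ne0$, the mean of this product over $z,n$ is therefore $O_J(1/H)$. Now $b$ is a nonzero polynomial in the parameters of the cube, so it vanishes on a proportion $O(1/J)$ of cubes. Thus
\[\E_{z,n}\|c_{d_0}(j)E_H(z,n,jd_0)\|_{U^{s+1}(J,2J]}^{2^{s+1}}\ll(\log J)^{O(1)}/J+O_J(1/H).\]
Since $j\mapsto u(z,n,jd_0)$ is a nilsequence, (U2) shows that \eqref{jen} tends to zero as $H\to\infty$ and then $J\to\infty$.
\end{proof}

\begin{lemma}\label{lift}
Let $\cY\subset\cY'\subset\cA_s$ be invariant $\sigma$-algebras. Suppose that $L^2(\cY')$ is spanned by invariant $L^\infty(\cY)$-modules of finite rank. If $\cX$ is independent of $\cY$, then it is independent of $\cY'$.
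\end{lemma}
\begin{proof}
Let the vector $\mathbf v$ be an orthonormal basis over $\cY$ of one of the modules. Then $\mathbf v\circ S=U\mathbf v$ with $U$ unitary and $\cY$-measurable. The vector $\mathbf w=\bE(\mathbf v|\cX\vee\cY)$ satisfies the same equation, and by independence it is a function on $(\D^\Z,\kappa)\times(\Omega,\cY)$.

The pointwise inner product of $\mathbf w$ and $\mathbf v$ is thus an invariant function on the product system $(\D^\Z,\kappa)\times(\Omega,\cA_s)$. By total ergodicity and Lemma \ref{spec}, the two factors share no eigenvalue except $1$. So this function does not depend on the first coordinate. Neither does $\mathbf w$, which is its vector of coefficients. Hence $\mathbf w$ is $\cY$-measurable, as required.
\end{proof}

\section{Disjointness from piecewise nilsequences}\label{sec5}
\begin{theorem}\label{indep}
$\cX$ is independent of $\cA_s$ for every $s\ge0$.
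\end{theorem}

The case $s=0$ is Lemma \ref{base}. Let $s\ge1$, put $\cA'=\cA_{s-1}$, and assume that $\cX$ is independent of $\cA'$.

\subsection{Nilcharacters}
A \emph{nilcharacter} of degree $s$ is a vector-valued nilsequence $\Psi(g(\cdot)\Gamma)$ of unit length such that the last group $G_s$ of the filtration acts on $\Psi$ by a character. For $s\ge2$, call an internal nilcharacter \emph{trivial} if it agrees with a nilsequence of degree $s-1$ on each box of side $O(P)$. For $s=1$, call $e(\theta n+\theta'd)$ trivial if $\theta,\theta'$ are within $O(1/P)$ of fixed rationals. We use two facts from \cite[Section 6 and Appendix E]{GTZ}, both elementary for $s=1$.

\begin{itemize}
\item[(N1)] Nilsequences of degree $s$ are approximated, uniformly in $g$, by sums of products of a coordinate of a nilcharacter and a nilsequence of degree $s-1$. Nilcharacters are closed under tensor products, conjugation and linear substitutions. For every $v$, the function $\chi(\cdot+v)\otimes\bar\chi$ has degree $s-1$.
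\item[(N2)] A nilcharacter is trivial if it correlates with a nilsequence of degree $s-1$ on the intersection of a box of side $\asymp P$ with a residue class to a fixed modulus.
\end{itemize}

Fix a piecewise nilcharacter $(\chi_t)$ of degree $s$. Let $R=\Z[\beta^{\pm1},\sigma^{\pm1}]$. For $m=\beta^i\sigma^h$ put
\[\chi^m_t(n,d)=\chi_{t+i}(n+hd,d),\]
and extend this to $m\in R$ by tensor products and conjugation. Let $K_t$ be the subgroup of those $m$ for which $\chi_t^m$ is trivial. The condition $m\in K_t$ is a countable union of internal conditions, so it is measurable. We have
\begin{equation}\label{cov}
\beta K_{t+1}=K_t,\qquad\sigma K_t=K_t,\qquad(\sigma-1)^{s+1}R\subset K_t.
\end{equation}
To see the last relation, note that $(g(n+|v|d,d))_{v\in\{0,1\}^{s+1}}$ lies in the Host--Kra cube group of $G$. It is polynomial in $(n,d)$ for the filtration induced from $G^{2^{s+1}}$. The last group of that filtration consists of tuples in $G_s$ with alternating product $1$, and it fixes $\bigotimes_v\cC^{|v|}\Psi$. So this tensor product has degree $s-1$.

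For monomials $m$, let $u_m$ be the phase of the first nonzero coordinate of $\chi^m_t(n,p)$. Extend by $u_{m+m'}=u_mu_{m'}$. By (N1), $\chi^m$ equals $u_m$ times an $\cA'$-measurable unit vector. By (N2), with (U2) and (U3) to pass to primes,
\begin{equation}\label{dich}
\bE(u_m|\cA')=u_m1_{m\in K_t}.
\end{equation}
Also, with $a_{m,h}$ unimodular and $\cA'$-measurable,
\begin{equation}\label{act}
u_m\circ S^h=a_{m,h}\,u_{\beta^{\lfloor\eta+h\tau\rfloor}\sigma^hm}.
\end{equation}
Let $\cA$ be generated by $\cA'$ and the $u_m$. As $\chi$ varies, the spaces $L^2(\cA)$ span $L^2(\cA_s)$. So it suffices to prove that $\cX$ is independent of $\cA$.

\subsection{Recurrent frequencies}
Consider measurable families of subgroups $K^*_t\supset K_t$ that satisfy \eqref{cov}. Call such a family \emph{admissible} if $\cX$ is independent of the invariant $\sigma$-algebra $\cY$ generated by $\cA'$ and the functions $u_m1_{m\in K^*_t}$.

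The family $K_t$ is admissible, and so is the union of an increasing sequence of admissible families. Since $R$ is countable, there is an admissible family that is maximal up to null sets. Fix it. By \eqref{dich}, $\bE(u_m|\cY)=0$ where $m\notin K_t^*$.

\begin{lemma}\label{norec}
For every $m\in R$,
\[\lim_{J\to\infty}\E_{i,i'\le J}\ \bP\big(\beta^im\notin K^*_t,\ (\beta^i-\beta^{i'})m\in K^*_t\big)=0.\]
\end{lemma}
\begin{proof}
Let $\zeta$ be a uniformly random character of $R/K^*_t$. The map $(t,\zeta)\mapsto(t+1,\zeta\circ\beta)$ preserves the measure. Apply the ergodic theorem to $\zeta(m)$ and take Fourier coefficients in $\zeta$. For almost every $t$ and every class $c\in R/K^*_t$, the set $\{i\ge1:\beta^im\in c\}$ then has a density $d_t(m,c)$. By Parseval's identity, the limit in the lemma is $\bE\sum_{c\ne0}d_t(m,c)^2$.

Suppose that this is positive. If $c\ne0$ and $d_t(m,c)>0$, then by \eqref{cov} some $c'=(\sigma-1)^jc$ is nonzero and fixed by $\sigma$. It satisfies $d_t((\sigma-1)^jm,c')>0$. Enlarge $K^*_t$ by adjoining all $\sigma$-fixed classes $c$ with $d_t(m',c)>0$ for some $m'$. The new family is strictly larger with positive probability. It satisfies \eqref{cov}, because $d_{t+1}(m',c)=d_t(m',\beta c)$.

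Enumerate $R$. Let $\Sigma_t^j$ be the set of sums of at most $j$ terms $\pm c$, where $c$ is fixed by $\sigma$ and $d_t(m',c)>1/j$ for one of the first $j$ elements $m'$. These sets have size $O_j(1)$, satisfy $\beta\Sigma^j_{t+1}=\Sigma^j_t$, and exhaust the new classes. By \eqref{act}, the functions $u_c$, $c\in\Sigma_t^j$, with measurably chosen representatives, span an invariant $L^\infty(\cY)$-module of finite rank. By Lemma \ref{lift} the larger family is admissible. This contradicts maximality.
\end{proof}

The continuous parameter $\tau$ turns this statement about averages into multiple mixing.

\begin{lemma}\label{mix}
Let $u=a\,u_m1_{m\notin K^*_t}$, where $a$ is $\cA'$-measurable and $|a|\le1$. For all $r$ and $\gamma>0$ there is an $H_0$ such that
\[\Big|\bE\prod_{i\le r}\cC^iu\circ S^{h_i}\Big|\le\gamma\]
whenever $\mathbf h$ has an $H_0$-isolated entry.
\end{lemma}
\begin{proof}
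Call a measurable map $\phi:\R\to R$ a \emph{path} if $\phi(y+1)=\beta\phi(y)$. Say that $h_1$ is the isolated entry, and put $m_1=\beta^{\lfloor\eta+h_1\tau\rfloor}m$. By \eqref{cov}--\eqref{act}, the correlation is at most the probability of an event
\[E=\Big\{m_1\notin K^*_t,\quad m_1+\sum_{l=2}^r\phi_l(\eta+h_l\tau)\in K^*_t\Big\},\]
where the $\phi_l$ are paths. We show by induction on $r$ that, for each $m$, $\bP(E)\to0$ as $H_0\to\infty$, uniformly in the paths. For $r=1$ the event is empty.

For $r\ge2$, the invariance of $\bP$ lets us assume that $h_r=0$. Let $E_i$ be the event obtained by replacing $\tau$ with $\tau+i/h_1$. For $i\le J$ we have $\bP(E_i)=\bP(E)+O(J/H_0)$, since $\tau$ is uniform. Hence
\[\bP(E)^2\le\E_{i,i'\le J}\bP(E_i\cap E_{i'})+O(J/H_0).\]
On $E_i\cap E_{i'}$, subtract the two relations. The path $\phi_r$ cancels, the other paths are replaced by new ones, and $m_1$ is replaced by $(\beta^i-\beta^{i'})m_1$.

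The case in which this element lies in $K_t^*$ has small average probability when $J$ is large, by Lemma \ref{norec} and invariance. With $J$ fixed, the other case is covered by the induction hypothesis.
\end{proof}

\subsection{A joining of too high complexity}
\begin{proof}[Proof of Theorem \ref{indep}]
Suppose that some $g:\D^\Z\to\D$ of mean zero has $\bE(g\circ\pi|\cA)\ne0$. Only countably many functions are involved below, so we may pass to a standard factor of $\Omega$ when forming joinings.

View $\mathbf u=(u_m)$ as a character of $R$. By \eqref{dich}, given $\cA'$ it is uniform on a coset of the annihilator of $K_t$. By \eqref{act}, $S$ acts on these cosets by affine maps.

Over a common point of the factor $\cA'$, choose $\mathbf u_1,\mathbf u_2,\mathbf u_3$ independently in the coset and put $\mathbf u_4=\mathbf u_1\bar{\mathbf u}_2\mathbf u_3$. Then choose $x_1,\dots,x_4\in\D^\Z$ conditionally independently, each with the law of $\pi$ given the corresponding point of $\cA$. This defines an invariant self-joining $\lambda$ of $\kappa$. Any three of the $x_i$ are independent, because any three of the $\mathbf u_i$ are independent given $\cA'$, and $\cX$ is independent of $\cA'$. On the other hand,
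\[\lambda(g\otimes\bar g\otimes g\otimes\bar g)=\bE\sum_{c\in R/K_t}\big|\bE\big((g\circ\pi)\bar u_c\,\big|\,\cA'\big)\big|^4>0.\]

There is a $\Theta\in L^\infty(\cA)$ with $\lambda(g\otimes\bar g\otimes g'\otimes\bar g)=\bE\,(g'\circ\pi)\Theta$ for all $g'$. The functional
\[v\mapsto\lambda\big(g\otimes\bar g\otimes\bE(v|\cX)\otimes\bar g\big)\]
on $L^2(\cA)$ is therefore nonzero at $v=\bar\Theta$. It vanishes on $L^2(\cY)$, where $\bE(v|\cX)$ is constant. So it is nonzero at some $u$ of the form in Lemma \ref{mix}.

Choose a new point $\omega\in\Omega$ with $\pi(\omega)=x_3$, conditionally independent of everything else given $x_3$. Each of the triples $(x_1,x_2,\omega)$ and $(x_4,x_2,\omega)$ is independent. The formula
\[\int(\Xi g_1)\,\bar g_4\,d\kappa=\bE\,g_1(x_1)\overline{g(x_2)}\,u(\omega)\overline{g_4(x_4)}\]
defines a nonzero contraction $\Xi$ of $L^2(\kappa)$. Choose a monomial $g_0$ in the coordinates and their conjugates with $\Xi g_0\ne0$, and put $c=\|\Xi g_0\|^2/2$. By the spectral theorem and Jensen's inequality,
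\[\int\big((\Xi^*\Xi)^jg_0\big)\,\bar g_0\,d\kappa\ge c^j\qquad(j\ge1).\]

Glue $2j$ copies of the joining $(x_1,x_2,\omega,x_4)$ end to end, relatively independently, reversing every second copy. We obtain an invariant joining with nodes $y_0,\dots,y_{2j}$ and, in the $i$-th copy, side variables $(x^{(i)},\omega^{(i)})$. These side variables are independent of $y_{i-1}$, and hence of all earlier copies. Thus $y_0$ and all the $x^{(i)},\omega^{(i)}$ are jointly independent. Put
\[G_h=g_0(A^hy_0)\prod_{i=1}^{2j}\cC^{i-1}\Big(\overline{g(A^hx^{(i)})}\,u(S^h\omega^{(i)})\Big),\qquad w_h=\overline{g_0(A^hy_{2j})}.\]
Then $\bE G_hw_h\ge c^j$ for every $h$.

By polynomial complexity, $(w_h)_{h\in[H]}$ lies almost surely within $1/H$ of a set of $H^{C'}$ vectors, where the integer $C'$ depends only on $C$ and $g_0$. Let $r=4C'$, and take $H_0$ from Lemma \ref{mix} with $\gamma=c^{2r}$. If $\mathbf h$ has an $H_0$-isolated entry, independence gives
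\[\Big|\bE\prod_l\cC^lG_{h_l}\Big|\le\gamma^{2j}=c^{4rj}.\]
Now Lemma \ref{holder}, with $H=\lceil c^{-8j}\rceil$, yields
\[c^j\le H^{-1}+H^{1/4}\big(O(H^{-r/2})+c^{4rj}\big)^{1/r}\ll c^{2j}.\]
The implied constant does not depend on $j$, and $0<c\le1/2$. This is false for large $j$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{bil}}\label{sec6}
\begin{proof}[Proof of Theorem \ref{bil}]
We first show that, for disjoint intervals as in Section \ref{sec3},
\begin{equation}\label{key}
\E_x\<\nu_xU'_x,U_x\>=o(1).
\end{equation}
Any ultralimit of $\E_x\<\rho_{Z(x)}U'_x,F_{Z(x)}\>$ is the integral over $\Omega$ of $\rho\bar F$ times the zeroth coordinate of $\pi$. The first factor is $\cA_s$-measurable by Lemma \ref{struct}. The second is $\cX$-measurable and has mean zero. The integral therefore vanishes by Theorem \ref{indep}. Since $\delta$ in Proposition \ref{glue} is arbitrary, \eqref{key} follows.

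By Lemma \ref{major}, it remains to prove that $\E_{m\le M}\nu(m)|\E_{p\in PI}f(pm)|^2=o(1)$. Split $I$ into $J$ equal intervals and expand the square. The diagonal terms contribute $O(1/J)$. For two different intervals with left endpoints $a,a'$, put $Y=aa'P^2M$. The substitution $x+n=pp'm$ gives
\[\E_x\<\nu_xU'_x,U_x\>=\E_{p,p'}\E_{m\le Y/pp'}\nu(m)f(pm)\overline{f(p'm)}+o(1).\]
Replacing $Y/pp'$ by $M$ costs $O(1/J)+o(1)$. Now use \eqref{key} and let $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L=\log N$, and let $\cQ$ be the set of primes between $\exp(L^{2\epsilon})$ and $\exp(L^{1-2\epsilon})$. Landau's formula $|\PP_k(N)|\sim N(\log L)^{k-1}/((k-1)!L)$ gives, uniformly for $p\in\cQ$,
\[\frac{|\PP_{k-1}(N/p)|}{(k-1)|\PP_k(N)|}=\frac{1+o(1)}{p\log L}.\]
Give $n\in\PP_k(N)$ the weight $|\{p\in\cQ:p\mid n\}|/(k-1)$. This is at most $1$ when $n>\sqrt N$, and its mean is $1-4\epsilon+o(1)$. Hence
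\[\E_{n\in\PP_k(N)}f(n)=\frac1{\log L}\sum_{p\in\cQ}\frac1p\,\E_{m\in\PP_{k-1}(N/p)}f(pm)+O(\epsilon)+o(1).\]
Split $\cQ$ into intervals $(P,(1+\epsilon)P]$. On each, replace $1/p$ by $1/P$ and $N/p$ by $M=N/P$, at a total cost of $O(\epsilon)+o(1)$. The resulting sum is $o(1)$ by the Cauchy--Schwarz inequality and Theorem \ref{bil}. Let $\epsilon\to0$.
\end{proof}

\section{Equidistribution of orbits}\label{sec7}
\begin{proof}[Proof of Corollary \ref{ratner}]
By Ratner's theorem \cite{Ra}, every orbit of an $\operatorname{Ad}$-unipotent element has homogeneous closure and is generic for the homogeneous measure on it, which is ergodic. Apply this to $u^q$. Finitely many translates of its orbit closure cover the connected manifold $\overline{\{u^nx\}}$, so the two closures coincide. Thus $\lambda$ is totally ergodic.

Let $g$ be Lipschitz with compact support. Every nonzero block of $g(u^nx)$ of length $\ell$ contains a time at which the orbit is in the support. Since $\|\operatorname{Ad}u^i\|\ll\ell^{\dim G}$ for $|i|\le\ell$, the block is determined to within $1/\ell$ by this time and by the position at that time to within $\ell^{-O(1)}$. So $g(u^nx)$ has polynomial complexity, and Theorem \ref{main} applies. General $g$ follow by approximation.
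\end{proof}

\begin{proof}[Proof of Corollary \ref{systems}]
For Lipschitz $g$, the function $g(T^nx)$ satisfies the hypotheses of Theorem \ref{main}. This gives the first assertion.

For the skew product, induction on the coordinate gives $d(T^nx,T^ny)\ll n^{O(1)}d(x,y)^\gamma$ for some $\gamma>0$. This implies the covering condition. The unique invariant measure is Lebesgue measure. An eigenfunction whose eigenvalue is a root of unity takes finitely many values. It is also an eigenfunction for all rotations of $x_d$, since they commute with $T$. So it does not depend on $x_d$, and by induction it is constant. Hence $T$ is totally ergodic.
\end{proof}

\appendix
\section{Sieve lemmas}
For squarefree $q$ put $\xi_q(n)=\prod_{\varpi\mid q}(1_{\varpi\mid n}-1/\varpi)$. Let $L=\log M$.

\begin{lemma}\label{level}
Let $\phi:\N\to\D$ satisfy $N_\phi(H)\le(PH)^D$ for all $H\ge2$, and put $c=1/(120D+10)$. If $P\le M^c$ and $2\le Q\le M^c$ is an integer, then
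\[\sum_{Q<q\le2Q}|\E_{m\le M}\phi(m)\xi_q(m)|\ll Q^{-1/8},\]
where $q$ runs over squarefree integers with all prime factors above $L^8$.
\end{lemma}
\begin{proof}
Write the sum as $\E_m\phi\psi$, where $\psi=\sum_qc_q\xi_q$ and $|c_q|=1$. Let $H=Q^2$, and let $r$ be the least even integer with $Q^{r/8}\ge(PH)^D$. Then $Q^r\le M^{1/5}$ and $r\le L$. Shift $m$ by $h\in[H]$. By Lemma \ref{holder}, it suffices to prove for $v\in\D^H$ that
\[\E_m\Big|\sum_qc_qX_q(m)\Big|^r\ll(2Q^{-1/4})^r,\qquad X_q(m)=\E_hv_h\xi_q(m+h).\]
Since $H\ge q$, we have $|X_q|\le2\prod_{\varpi\mid q}(2/\varpi)\le2Q^{-1/4}\prod_{\varpi\mid q}2\varpi^{-3/4}$.

Expand the power. A term has mean zero over its period if some prime divides exactly one of its $r$ moduli. Incomplete periods contribute at most $Q^{3r}/M\le Q^{-2r}$ in total. The remaining terms contribute at most
\[(2Q^{-1/4})^r\prod_{\varpi>L^8}\big((1+2\varpi^{-3/4})^r-2r\varpi^{-3/4}\big).\]
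Each factor of the product is at most $1+4r^2\varpi^{-3/2}$, so the product is $O(1)$.
\end{proof}

\begin{lemma}\label{major}
Let $\Phi(m)=|\E_{p\in PI}f(pm)|^2$. In the range \eqref{range},
\[\E_{m\in\PP_j(M)}\Phi(m)\ll_{j,\epsilon}\E_{m\le M}\nu(m)\Phi(m)+o(1).\]
\end{lemma}
\begin{proof}
Each function $f(pm)\overline{f(p'm)}1_{(m,W)=1}$ satisfies the hypothesis of Lemma \ref{level} with $D=4C+1$. Let $c$ be as in that lemma, and put $z=L^{8(j+2)}$.

Let $d$ run over the squarefree integers up to $M^{c/2}$ with exactly $j-1$ prime factors, all above $z$. By the theorems of Landau and Mertens, all but a proportion $o(1)$ of $\PP_j(M)$ consists of numbers $d\varpi$ with $\varpi>M^c$.

For each $d$, take upper bound linear sieve weights $\lambda_e^{(d)}$ of level $M^{c/2}$, for the primes in $(z,M^{c/4}]$ that do not divide $d$; see \cite{IK}. They satisfy $|\lambda_e^{(d)}|\le1$ and $\sum_e\lambda^{(d)}_e/e\ll(\log z)/L$. The function
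\[\sum_d\sum_e\lambda_e^{(d)}1_{de\mid m}=\sum_{q\le M^c}c_q\xi_q(m)\]
is nonnegative, and it is at least $1$ on the numbers $d\varpi$. From $1_{de\mid m}=\sum_{q\mid de}\frac q{de}\xi_q(m)$ we get $c_q\ll L^j$ and $c_1\ll(\log L)^{j-1}(\log z)/L$. Every $q>1$ that occurs has all its prime factors above $z$. So Lemma \ref{level} gives
\[\E_{m\in\PP_j(M)}\Phi\ll(\log z)\,\E_{m\le M}1_{(m,W)=1}\Phi+L^{j+1}z^{-1/8}+o(1).\]
Finally, $\log z\ll_{j,\epsilon}\log\log P\ll W/\varphi(W)$.
\end{proof}

We have $\nu=\sum_{q\mid W}\frac{\mu(q)q}{\varphi(q)}\xi_q$. Let $\nu^Q$ be the part of this sum with $q\le Q$.

\begin{lemma}\label{small}
In the notation of Section \ref{sec3}, let $F=\E_{p\in\cP}w_p$ and $F'=\E_{p'\in\cP'}w_{p'}$ be averages of interleavings. For large $P$, all $x$ and all $Q\ge2$,
\[\<(\nu_x-\nu_x^Q)F',F\>\ll Q^{-c},\]
where $c>0$ depends only on $C$.
\end{lemma}
\begin{proof}
It suffices to treat $\psi=\nu_x^{2Q}-\nu_x^Q$ with $Q\le W$. Write $\lesssim$ for bounds that hold up to a power of $\log2Q$. The function $\psi$ has period $V=\prod_{\varpi\mid W,\,\varpi\le2Q}\varpi$. All its fixed moments are $\lesssim1$, because $|\psi(n)|\le\prod_{\varpi\mid V}(1+2|\xi_\varpi(x+n)|)$. Put
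\[r=4(C+3),\qquad r'=r^2,\qquad H=\lceil Q^{1/(8rr')}\rceil,\qquad H'=H^{2r}.\]
The shifts of $n$ below, and completion of the range of $n$ to full periods, cost $\lesssim P^{-2}$.

Lemma \ref{holder}, applied in the direction $p$, gives
\begin{gather*}
|\<\psi F',F\>|\lesssim H^{-1}+H^{1/4}\big(\E_{\mathbf h\in[H]^r}|T(\mathbf h)|\big)^{1/r},\\
T(\mathbf h)=\E_{p,p',n}\prod_i\cC^i(\psi w_{p'})(n+h_ip).
\end{gather*}
Along the direction $p'$, the product of the $r$ translates of $w_{p'}$ lies within $2r/H'$ of a set of $H'^{(C+3)r}$ vectors. A second application gives
\begin{gather*}
|T(\mathbf h)|\lesssim H'^{-1}+H'^{1/4}\big(\E_{\mathbf h'\in[H']^{r'}}|T(\mathbf h,\mathbf h')|\big)^{1/r'},\\
T(\mathbf h,\mathbf h')=\E_{p,p'}\E_{n\bmod V}\prod_{i,l}\psi(n+h_ip+h'_lp').
\end{gather*}
We claim that $T(\mathbf h,\mathbf h')\ll Q^{-1/3}\ll H'^{-r'/2}$ when both tuples have an isolated entry. Granting this, $|T(\mathbf h)|\lesssim H'^{-1/4}=H^{-r/2}$ whenever $\mathbf h$ has an isolated entry. Then $|\<\psi F',F\>|\lesssim H^{-1/4}$, which proves the lemma.

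To prove the claim, say that $h_1$ and $h_1'$ are isolated, and put
\[\Delta=\prod_{i>1}(h_1-h_i)\prod_{l>1}(h'_1-h'_l),\qquad0<|\Delta|\ll Q^{1/2}.\]
Take the absolute value of the mean over $n$. By the Brun--Titchmarsh inequality, we may then replace $p,p'$ by uniform residues modulo $V$, losing a factor $\lesssim1$. Expand each $\psi$ in terms of moduli $q_{il}$, and factor the average over the primes $\varpi\mid V$.

A prime that divides some $q_{il}$ contributes $O(1/\varpi)$. Suppose that $\varpi\mid q_{11}$ and $\varpi\nmid\Delta$. If $\varpi$ divides no other modulus, it contributes $0$. Otherwise it contributes $O(\varpi^{-2})$, since the two linear forms concerned are independent modulo $\varpi$. Inserting the factor $(q_{11}/Q)^{1/2}\ge1$, we obtain
\[|T(\mathbf h,\mathbf h')|\lesssim Q^{-1/2}\prod_{\varpi\le2Q}\big(1+O(\varpi^{-1})+O(\varpi^{-1/2}1_{\varpi\mid\Delta})\big)\ll Q^{-2/5}.\qedhere\]
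\end{proof}

\section{A mean value in short intervals}\label{appB}
\begin{lemma}\label{short}
Let $g\in l^\infty(\N)$ be a fixed function of mean zero. Let $\cQ$ be the set of primes in $PJ$ that lie in a fixed reduced residue class, where $J\subset[1,2]$ is a fixed interval. Put $G(y)=\E_{p\in\cQ}\,p1_{p\mid y}\,g(y/p)$. For fixed $\gamma>0$,
\[\E_{y\le2Y}|\E_{n\le\gamma P}G(y+n)|=o(1).\]
\end{lemma}
\begin{proof}
The mean of $|G|$ over every initial interval is bounded, so it suffices to treat $y\in[Y_1,2Y_1]$ with $Y_1\asymp Y$. Put
\[B(t)=\E_{p\in\cQ}p^{-it},\qquad D(t)=\sum_{Y_1/2P\le m\le4Y_1/P}g(m)m^{-1-it}.\]
By the Parseval argument of \cite[Lemma 14]{MR}, the mean square of the short averages is
\[\ll\int_\R|B(t)D(t)|^2w(t)\,dt,\qquad w(t)=\min\big(1,Y_1/(\gamma P|t|)\big)^2.\]
The mean value theorem for Dirichlet polynomials gives $\int|D|^2w\ll_\gamma1$. It also shows that the range $|t|>Y^2$ contributes $o(1)$.

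By the zero-free half-plane of \cite{OA2} and Perron's formula, each fixed character $\chi$ satisfies
\[\sum_{n\le y}\Lambda(n)\chi(n)n^{-it}=1_{\chi=\chi_0}\frac{y^{1-it}}{1-it}+O\big(y^{19/20}\log^2(2+|t|)\big).\]
In view of \eqref{range}, this gives $B(t)\ll(1+|t|)^{-1}+o(1)$ for $|t|\le Y^2$. It remains to bound $\int|D(t)|^2(1+t^2)^{-1}dt$. Here $D(t)\ll1$, and $D(t)\to0$ for each fixed $t$ by partial summation. Dominated convergence finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKK} S. Arora, D. Karger, M. Karpinski, \emph{Polynomial time approximation schemes for dense instances of NP-hard problems}, J. Comput. System Sci. 58 (1999).
\bibitem{dJR} A. del Junco, D. Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{FKR} G. Forni, A. Kanigowski, M. Radziwi\l\l, \emph{Horocycle flows at product of two primes}, arXiv:2409.16687.
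\bibitem{FKL} K. Fr\c aczek, A. Kanigowski, M. Lema\'nczyk, \emph{Prime number theorem for regular Toeplitz subshifts}, arXiv:2004.10418.
\bibitem{FH} N. Frantzikinakis, B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018).
\bibitem{Fu} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967).
\bibitem{GT1} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{GT2} B. Green, T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem{GTZ} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Je} E. Jenvey, \emph{Strong stationarity and de Finetti's theorem}, J. Anal. Math. 73 (1997).
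\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk, M. Radziwi\l\l, \emph{Prime number theorem for analytic skew products}, Ann. of Math. 199 (2024).
\bibitem{Ki} J. King, \emph{Ergodic properties where order 4 implies infinite order}, Israel J. Math. 80 (1992).
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi, Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.
\bibitem{MR} K. Matom\"aki, M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l, T. Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. 220 (2020).
\bibitem{Mc} T. McAdam, \emph{Almost-primes in horospherical flows on the space of lattices}, arXiv:1802.08764.
\bibitem{Mu} C. M\"ullner, \emph{Automatic sequences fulfill the Sarnak conjecture}, Duke Math. J. 166 (2017).
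\bibitem{OA1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, September 2026, github.com/openai/math.
\bibitem{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem{Sa} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, IAS, 2010.
\bibitem{SU} P. Sarnak, A. Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015).
\bibitem{Sz} B. Szegedy, \emph{On higher order Fourier analysis}, arXiv:1203.2260.
\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem{TT} T. Tao, J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.
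\bibitem{Wa} M. N. Walsh, \emph{Local uniformity of multiplicative functions}, preprint, 2021.
\bibitem{We} F. Wei, \emph{Disjointness of M\"obius from asymptotically periodic functions}, arXiv preprint, 2018.
\end{thebibliography}
\end{document}
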